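# Intersections of loop-erased walks: the growth exponent in three dimensions exceeds 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the growth exponent of loop-erased random walk in $\mathbb Z^3$ is strictly larger than $3/2$. Hence two independent loop-erased walks intersect at each large scale with probability bounded below, and the three-dimensional uniform spanning tree has spectral dimension strictly below the mean-field value $4/3$. We also settle two questions of Lyons, Peres and Schramm on loop-erasures of general Markov chains.

## 1. Introduction

Let $M_n$ be the length of the loop-erasure of simple random walk in $\mathbb Z^3$, stopped on leaving the ball of radius $n$. Shiraishi [Sh] proved that the growth exponent
$$\beta=\lim_{n\to\infty}\frac{\log \mathbb E M_n}{\log n}$$
exists. Simulations give $\beta\approx1.624$.

### Previous results

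The classical bounds are $1<\beta\le5/3$ (Lawler [La]). Liu [Liu] obtained $\beta\ge1.0001$. The best known lower bound is $\beta\ge3/2$, proved in October 2026 by Cai [Cai].

Lyons, Peres and Schramm [LPS, Questions 6.3 and 6.4] asked two questions about a transient Markov chain $X$ and its loop-erasure $\mathrm{LE}(X)$.

- **(Q1)** If two independent copies $X,Y$ intersect infinitely often almost surely, must $\mathrm{LE}(X)$ and $\mathrm{LE}(Y)$ do so too?
- **(Q2)** Do $\mathrm{LE}(X_0,X_1,\dots)$ and $\mathrm{LE}(X_1,X_2,\dots)$ almost surely agree outside finite initial segments?

The answer to (Q1) is yes in $\mathbb Z^4$ (Lawler; see [LPS]) and in $\mathbb Z^3$ [Cai]. The answer to (Q2) is yes for chains with infinitely many cutpoints [LPS].

The value $3/2$ is critical for intersections. Two independent loop-erased walks in $\mathbb Z^3$ have of order $n^{2\beta-3}$ expected intersections at scale $n$. At $\beta=3/2$, the second moment method bounds their intersection probability at that scale below only by $c/\log n$.

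### New results

**Theorem 1.** $\beta>3/2$.

**Corollary 2.**

(a) There is $c>0$ such that, for all large $n$, two independent infinite loop-erased walks from $0$ in $\mathbb Z^3$ have, with probability at least $c$, at least $cn^{2\beta-3}$ common points $z$ with $n/4<|z|<n$.

(b) The spectral dimension of the uniform spanning tree of $\mathbb Z^3$ is strictly less than the Alexander–Orbach value $4/3$.

**Theorem 3.** The answer to (Q1) is no. There is an irreducible transient chain for which, almost surely, two independent copies with the same starting state intersect infinitely often while their loop-erasures intersect finitely often.

**Theorem 4.** The answer to (Q2) is yes for every transient chain on a countable state space.

Theorem 1 gives no explicit value for $\beta-3/2$. The chain in Theorem 3 is not reversible, and we do not settle (Q1) within the class of reversible chains.

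### Method

Our proof of Theorem 1 loosely resembles arguments of Peres, Sauerwald, Sousi and Stauffer [PSSS, Propositions 2.4 and 3.4]. They compare paths through an additional independent walk that hits them, restrict to a positive proportion of good points, and control the comparison with a bounded martingale.

Here the additional walk probes three disjoint branches of a spanning forest. Assuming $\beta\le3/2$, we show that it joins each branch with probability close to $1/3$. At good points, this forces a bounded Hilbert-space-valued martingale to move by a fixed amount at every scale, which is impossible. The Hilbert space comes from a three-root version of Cai's inequality, which we prove below.

## 2. Random walk estimates

Write $B(u,r)=\{w\in\mathbb Z^3:|w-u|<r\}$, and let $\langle f\rangle_{u,r}$ be the average of $f$ over this ball. For a path $\gamma$ from $u$, let $\gamma[r]$ be its initial segment up to and including its first vertex outside $B(u,r)$. Let $e_A(w)$ be the probability that simple random walk from $w$ never visits $A$. We write $\mathbf E_u$ for expectation when $\gamma$ is the infinite loop-erased walk from $u$. Positive constants $c,C$ may change from line to line.

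We use Wilson's algorithm, with vertices taken in any order. We also use that the wired uniform spanning tree (UST) of a finite set is stochastically dominated by that of any larger set, and by the UST of $\mathbb Z^3$. See [LP, Chapters 4 and 10].

The only quantitative input about $\beta$ in Theorem 1 is the following. Take two independent walks from $0$, stopped on leaving $B(0,n)$. Let $\mathrm{Es}(m,n)$ be the probability that the second avoids the part of the loop-erasure of the first after its last visit to $\partial B(0,m)$. By [LS, Corollary 1.3],
$$\mathrm{Es}(m,n)\le C(m/n)^{2-\beta},\qquad 1\le m\le n. \tag{1}$$

**Until the end of the proof of Theorem 1, assume for contradiction that $\beta\le3/2$.**

We need three standard facts (see [LL]). In the last two, $r\ge8$ and $f\ge0$.

- **(P1)** For $r\ge1$, a walk from $w$ visits $B(u,r)$ with probability at most $Cr/|w-u|$.
- **(P2)** If $f$ is subharmonic on $B(u,4r)$, then $\max_{B(u,3r)}f\le C\langle f\rangle_{u,4r}$.
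- **(P3)** If $f$ is subharmonic on $B(u,2r)$ and vanishes on $A\subset B(u,r+1)$, then $f(w)\le Ce_A(w)\max_{B(u,3r)}f$ for $w\in B(u,2r)$.

Fact (P3) follows from optional stopping, because a walk outside $B(u,2r)$ avoids $B(u,r+1)$ forever with probability at least $c$.

**Lemma 2.1.** Let $T$ be the UST of $\mathbb Z^3$, or the wired UST of a finite set containing $B(u,r)$. The probability that $u$ and $w$ are not connected in $T$ within $B(u,r)$ is at most $C(|u-w|/r)^{1/2}$. Consequently,
$$\mathbf E_u\, e_{\gamma[r]}(w)\le C(|u-w|/r)^{1/2}.$$

*Proof.* We may assume $u=0$ and $0<|w|\le r/100$. Put $n=\lfloor r/2\rfloor$ and $m=\lceil4|w|\rceil+4$. By domination and Wilson's algorithm, the probability is at most the probability that a walk from $w$ misses the loop-erasure of a walk from $0$, both stopped on leaving $B(0,n)$. Keep only the part of the loop-erasure after its last visit to $\partial B(0,m)$. By Harnack's inequality, the resulting probability is at most $C\,\mathrm{Es}(m,n)$. Now use (1).

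For the second claim, run Wilson's algorithm in $\mathbb Z^3$ from $u$ and then from $w$. If the second walk never visits $\gamma[r]$, the two vertices are not connected within $B(u,r)$. ∎

The next lemma is a variant of comparisons in [Ma].

**Lemma 2.2.** Let $r\ge8$, and let $\Gamma,A\subset\mathbb Z^3$ with $A\cap B(u,4r)=\emptyset$. Stop walks if and when they hit $\Gamma$. Let $\zeta$ be the loop-erasure of such a walk from $u$, and let $h(z)$ be the probability that such a walk from $z$ visits $A$. Then, for every $\Phi\ge0$,
$$\mathbb E\big[\Phi(\zeta[r]);\ \zeta\cap A\ne\emptyset\big]\le C\,\mathbf E_u\big[\Phi(\gamma[r])\big]\,\langle h\rangle_{u,4r}.$$

*Proof.* Fix a possible value $\eta=(\eta_0,\dots,\eta_k)$ of $\zeta[r]$. We may assume it is disjoint from $\Gamma$. Decompose the walk at its last visits to $\eta_0,\dots,\eta_k$. This bounds $\mathbb P(\zeta[r]=\eta,\ \zeta\cap A\neq\emptyset)$ by
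$$6^{-k}\prod_{j=0}^kG_j\cdot\mathbb P_{\eta_k}\big(\text{leave }B(u,2r)\text{ before returning to }\eta\big)\cdot\max_{B(u,3r)}h.$$
Here $G_j$ is the Green function at $(\eta_j,\eta_j)$ for the walk killed on $\Gamma\cup\{\eta_0,\dots,\eta_{j-1}\}$.

Removing $\Gamma$ increases each $G_j$. The middle probability is at most $C$ times the probability of never returning to $\eta$. After these changes, the factors preceding the maximum multiply to the probability that $\gamma[r]=\eta$. Finally, $h$ is subharmonic off $A$, so (P2) applies. ∎

**Lemma 2.3.** If $|a-u|=1$, $s\ge8$, $\rho\ge1000s$ and $w\in B(u,4s)$, then
$$\mathbf E_u\big[e_{\gamma[s]}(a)\,e_{\gamma[\rho]}(w)\big]\le C\rho^{-1/2}.$$

*Proof.* Let $\gamma_u,\gamma_w$ be the paths to infinity in the UST of $\mathbb Z^3$. Sampling $\gamma_u$ first gives
$$e_{\gamma_u[\rho]}(w)\le\mathbb P\big(\gamma_w\cap\gamma_u[\rho]=\emptyset\mid\gamma_u\big).$$
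Now sample $\gamma_w$ first, and apply Lemma 2.2 with $r=s$, $\Gamma=\gamma_w$ and $A=B(u,\rho)^c$. By Lemma 2.1, the required expectation is at most $Cs^{-1/2}\,\mathbb E\langle h\rangle_{u,4s}$. By (P3), $h(z)\le Ce_{\gamma_w[\rho/8]}(z)$ on $B(u,4s)$. Lemma 2.1 then gives $\mathbb E\langle h\rangle_{u,4s}\le C(s/\rho)^{1/2}$. ∎

The last lemma of this section is a weak discrete form of the Alt–Caffarelli–Friedman principle [ACF]. What matters is that its exponent exceeds $1/2$.

**Lemma 2.4.** Let $8\le s\le\rho$. Suppose $g:B(u,3\rho)\to[-1,1]$ is harmonic at every point of $B(u,2\rho)$ where it is nonzero. If $\langle g\rangle_{u,s}=0$, then
$$\langle|g|\rangle_{u,s}\le C(s/\rho)^{11/20}.$$

*Proof.* Take $u=0$ and put $\phi(z)=4|z|/\rho-2$. Let $g_\pm$ be the positive and negative parts of $g$. Set $U_\pm=\max(g_\pm,\phi)$ on $B(0,2\rho)$, and $U_\pm=\phi$ elsewhere. The function $\phi$ is convex and is at least $1$ when $|z|\ge3\rho/4$. Hence $U_\pm$ are nonnegative and subharmonic on all of $\mathbb Z^3$. Also $U_+U_-=0$ on $B(0,\rho/2)$.

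Let $X_t$ start at $0$ and jump at rate $1$ along each of the six unit vectors $\xi_i$. For $U=U_\pm$, write $\nabla_iU(z)=U(z+\xi_i)-U(z)$ and
$$I=\mathbb E\,U(X_t)^2,\qquad J=t\sum_i\mathbb E(\nabla_iU(X_t))^2,\qquad p=\mathbb P(U(X_t)>0).$$
Subharmonicity gives $t\,dI/dt\ge J$.

Expand $U(X_t)$ in Charlier polynomials of the six independent Poisson jump counts. Let $a_k$ be the squared norm of the component of degree $k$. The standard identities are
$$\operatorname{Var}U(X_t)=\sum_{k\ge1}a_k,\qquad J=\sum_{k\ge1}ka_k,\qquad a_1=t\sum_i\big(\mathbb E\nabla_iU(X_t)\big)^2.$$
Thus $\operatorname{Var}U(X_t)\le(J+a_1)/2$, as in [HP].

The positive part of $\nabla_iU$ is supported where $U(\cdot+\xi_i)>0$, and its negative part where $U>0$. The absolute value of its mean is at most the larger of the means of these parts. Cauchy–Schwarz therefore gives $a_1\le p'J$, where
$$p'=\max\Big\{p,\ \max_i\mathbb P(U(X_t+\xi_i)>0)\Big\}\le\min\{1,\ p+Ct^{-1/2}\}.$$
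Cauchy–Schwarz also gives $\operatorname{Var}U(X_t)\ge(1-p)I$. Hence $J/I\ge2(1-p)/(1+p')$.

Choose constants $t_0,t_1>0$ so that $p_++p_-\le1.01$ and $p'_\pm\le p_\pm+0.01$ whenever $t_0\le t\le t_1\rho^2$. For such $t$, suppose by symmetry that $p_+\le0.505$. Then
$$t\frac d{dt}\log(I_+I_-)\ge\tfrac54(1-p_+)+(1-p_-)\ge\tfrac{11}{10}.$$

We may assume $t_0s^2\le t_1\rho^2$, as otherwise the lemma is trivial. At time $t_1\rho^2$ we have $I_\pm\le C$. At time $t_0s^2$, the local limit theorem gives $I_\pm\ge c\langle g_\pm\rangle_{0,s}^2$, and $\langle g_\pm\rangle_{0,s}=\frac12\langle|g|\rangle_{0,s}$. Integrating between these times yields $\langle|g|\rangle_{0,s}^4\le C(s/\rho)^{11/5}$. ∎

## 3. A three-coloured forest

Let $K$ be a large constant and $R$ a large integer. Wire the complement of $B(0,2KR)$ to a single vertex $o_3$. Put $o_1=0$ and $o_2=(R,0,0)$. Call these three vertices *roots*.

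Let $F$ be uniform among spanning forests with three trees, one containing each root. The *colour* of a vertex $u$ is its root, and $\gamma_u$ is its path to that root. Write $u|v|w$ for the event that $u,v,w$ have three different colours. No constant below depends on $R$.

**Lemma 3.1.** There is a dyadic cube $Q_0$ of side $N\asymp R$, at distance at least $100N$ from the roots, such that
$$\sum_{v\in Q_0}\ \sum_{a,a'\text{ neighbours of }v}\mathbb P(a|v|a')\ge c. \tag{2}$$

*Proof.* Let $T$ be the UST of the wired graph, and let $m$ be the branch point of $o_1,o_2,o_3$ in $T$. By Lemma 2.1, for large $K$ we have $m\in B(0,KR)$ with probability at least $1/2$. The point $m$ lies on both paths $o_1\to o_3$ and $o_2\to o_3$. So (P1) gives a constant $\varepsilon\in(0,1)$ such that, with probability at least $1/4$,
$$m\in W:=B(0,KR)\setminus\big(B(o_1,\varepsilon R)\cup B(o_2,\varepsilon R)\big).$$

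When $m=v\in W$, delete the edges $va$ and $va'$ leading towards $o_1$ and $o_2$. This gives a forest satisfying $a|v|a'$. The forest and $(v,a,a')$ determine $T$.

By the matrix-tree theorem, the number of our forests divided by the number of spanning trees is a $2\times2$ principal minor of the inverse Dirichlet Laplacian. By transience it is at most $C$. Thus (2) holds with $W$ in place of $Q_0$. Cover $W$ by boundedly many dyadic cubes of side $N\in(\varepsilon R/400,\varepsilon R/200]$, each meeting $W$, and choose the one with the largest sum. ∎

Let $\Lambda$ be the set of vertices within distance $20N$ of $Q_0$, and put
$$\lambda(r)=r^{1/2}N^{-3/2}.$$
Let $\ell(u,v)$ be the probability that $u$ and $v$ have different colours. It satisfies the triangle inequality.

**Lemma 3.2.** For $u,v\in\Lambda$, we have $\ell(u,v)\le C\lambda(|u-v|)$.

*Proof.* If the colours differ, one of them is $o_1$ or $o_2$. By symmetry it suffices to bound $\mathbb Eh(v)$, where $h(w)$ is the conditional probability, given $\gamma_u$, that $w$ has a colour in $\{o_1,o_2\}$ different from that of $u$.

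By (P1), $h\le C/N$ on $\Lambda\cup B(u,3N)$. This settles the case $|u-v|\ge N$. Otherwise (P3) gives $h(v)\le CN^{-1}e_{\gamma_u[N]}(v)$. Apply Lemma 2.2, with both $\Gamma$ and $A$ equal to the set of roots, and then Lemma 2.1. ∎

Consider formal real linear combinations of pairs of vertices $[u,v]$, and extend $\ell$ linearly to them. Define a symmetric bilinear form $q$ as follows: $q([u,v],[u',v'])$ is the probability that the colour sets of $\{u,v\}$ and $\{u',v'\}$ are two different two-element sets. In particular,
$$q([u,v],[u,v])=0,\qquad q([u,v],[u,w])=\mathbb P(u|v|w).$$

The next lemma is our version of [Cai, Theorem 1.1]. It uses the same idea of extracting coefficients, here applied to stable polynomials.

**Lemma 3.3.** Every real combination $Y$ of pairs satisfies $\frac32q(Y,Y)\le\ell(Y)^2$.

*Proof.* A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. If $f$ and $g$ are stable, then $f(-\partial)g$ is stable or zero (the Lieb–Sokal lemma). Setting variables to $0$ also gives a stable or zero polynomial. See [LiSo, Wa].

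Let $\mathcal L_w$ be the graph Laplacian with a variable weight $w_e$ on each edge, and let $\Pi$ be the diagonal projection onto the roots. Let $\widehat Y$ be the real symmetric matrix obtained from $Y$ by replacing $[u,v]$ with $(\delta_u-\delta_v)(\delta_u-\delta_v)^{\mathsf T}$. Put
$$g(w,t)=\det(\mathcal L_w+t\Pi+\widehat Y),\qquad f(w)=\sum_F\prod_{e\in F}w_e.$$
The polynomial $f$ is the principal minor of $\mathcal L_w$ off the roots. When all variables lie in the upper half-plane, both matrices have positive definite imaginary part. So $f$ and $g$ are stable. Since $f$ is homogeneous, $f(\partial_w)g|_{w=0}$ is zero or has only real roots in $t$.

Let $\Theta_F$ be the matrix whose three rows are the indicators of the trees of $F$. The coefficient of $\prod_{e\in F}w_e$ in $g$ is
$$\det\big(tI_3+\Theta_F\widehat Y\Theta_F^{\mathsf T}\big).$$
To see this, pass to the basis consisting of the indicators of the descendant sets of the vertices in $F$. This change of basis has determinant $1$. In the new basis, each $w_e$ with $e\in F$ occurs only in the diagonal entry of its child endpoint, so the coefficient is the minor indexed by the roots.

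The matrix $\Theta_F\widehat Y\Theta_F^{\mathsf T}$ is the Laplacian of a triangle with real weights $A_1,A_2,A_3$. The displayed determinant equals
$$t^3+2t^2\sum_iA_i+3t\sum_{i<j}A_iA_j.$$
Averaging over $F$ shows that $t^3+2\ell(Y)t^2+\frac32q(Y,Y)t$ has only real roots. This is the claimed inequality. ∎

By Lemma 3.3, $\Sigma=\ell\otimes\ell-\frac32q$ is positive semidefinite. So
$$\|Y\|^2=\ell(Y)^2+\Sigma(Y,Y)$$
defines a Hilbert seminorm. It satisfies
$$|q(Y,Y')|\le\|Y\|\,\|Y'\|,\qquad \|[u,v]\|=\sqrt2\,\ell(u,v). \tag{3}$$
Together with Lemma 3.2, this gives
$$\mathbb P(u|v|w)\le C\lambda(|u-v|)\,\lambda(|u-w|),\qquad u,v,w\in\Lambda. \tag{4}$$

## 4. A distant walk joins the three colours equally often

Given vertices $a,b,x,y$ and $u\in\{a,b,x\}$, put
$$T_u=\mathbb P\big(a|b|x,\text{ and $y$ has the colour of }u\big).$$

**Proposition 4.1.** Let $a,b$ be neighbours, one of them in $Q_0$. Suppose $s\ge8$, $|x-b|\le s$ and $s\le\Delta:=|y-b|\le N$. Then
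$$|T_a-T_x|\le C(s/\Delta)^{1/20}\lambda(1)\lambda(s).$$

*Proof.* **Step 1: a determinant.** Condition on $\gamma_b$ and $\gamma_y$. If their colours differ, call the colour of $y$ colour 1, and call the unused colour colour 2. Let $h_i(w)$ be the conditional probability that $w$ has colour $i$. If the colours of $b$ and $y$ agree, put $h_1=h_2=0$.

Fomin's identity [Fo], read through Wilson's algorithm, states that conditionally
$$\mathbb P(a\to1,\ x\to2)-\mathbb P(a\to2,\ x\to1)=h_1(a)h_2(x)-h_2(a)h_1(x)=:D,$$
where $u\to i$ means that $u$ has colour $i$. Hence $T_a-T_x=\mathbb ED$.

Let $H_\rho$ be the event that $\rho$ is the least power of two, at least $8$, for which $\gamma_y$ meets $B(b,10\rho)$. Only values $\rho\le\Delta$ occur. On $H_\rho$ with $\rho>8$, the path $\gamma_y$ misses $B(b,5\rho)$. In that ball, $h_1$ and $h_2$ then vanish on $\gamma_b$ and are harmonic elsewhere.

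**Step 2: two bounds on $H_\rho$.** For $z\in B(b,4\rho)$ and $w\in\Lambda$, we claim
$$\mathbb P(z|w|y,\ H_\rho)\le C\frac\rho\Delta\,\lambda(\rho)\,\lambda(|z-w|). \tag{5}$$
Sample $\gamma_z$ and $\gamma_w$ first, and suppose their colours differ. Let $h$ be the conditional probability of receiving the remaining colour. The walk from $y$ must visit $B(b,10\rho)$ and then receive that colour. By (P1) and (P2), this has probability at most $C(\rho/\Delta)\langle h\rangle_{b,16\rho}$. Taking expectations and using (4) proves (5).

Next, for $\Phi\ge0$ and $w\in\Lambda$, we claim
$$\mathbb E\big[\Phi(\gamma_b[\rho])\,h_2(w);H_\rho\big]\le C\,\mathbf E_b\big[\Phi(\gamma[\rho])\big]\,\frac\rho\Delta\,\lambda(\rho)\,\lambda(\rho+|w-b|). \tag{6}$$
The left side equals $\mathbb E[\Phi(\gamma_b[\rho]);\ b|w|y,\ H_\rho]$. Sample $\gamma_w$ and $\gamma_y$ first; they determine $H_\rho$. When their colours differ, apply Lemma 2.2 with $\Gamma$ the union of these paths and the roots, and with $A$ the remaining root. This bounds the left side by $C\,\mathbf E_b[\Phi(\gamma[\rho])]$ times the average of $\mathbb P(z|w|y,H_\rho)$ over $z\in B(b,4\rho)$. Now (5) gives (6).

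**Step 3: scales $\rho\le1000s$.** Use $|D|\le h_2(a)+h_1(a)h_2(x)$. Bound the first term by (5), with $z=b$ and $w=a$. For the second, (P3) gives $h_1(a)\le Ce_{\gamma_b[\rho]}(a)$ if $\rho>8$, and we use $h_1(a)\le1$ if $\rho=8$. Then (6) and Lemma 2.1 give
$$\mathbb E[|D|;H_\rho]\le C\frac\rho\Delta\,\lambda(1)\lambda(s). \tag{7}$$

**Step 4: scales $\rho>1000s$.** Put $m_i=\max_{B(b,3\rho)}h_i$. We may assume $m_1m_2>0$, since otherwise $D=0$. Rotate the pair $(h_1/m_1,h_2/m_2)$ in $\mathbb R^2$ to a pair $(g,\tilde g)$ with $\langle g\rangle_{b,4s}=0$. Rotation preserves the determinant, so
$$D=m_1m_2\big(g(a)\tilde g(x)-\tilde g(a)g(x)\big).$$

On $B(b,3\rho)$, the functions $|g|$ and $|\tilde g|$ are subharmonic, bounded by $\sqrt2$, and zero on $\gamma_b$. By (P2) and (P3),
$$|D|\le Cm_1m_2\,e_{\gamma_b[s]}(a)\,\langle|g|\rangle_{b,4s}\,\langle|\tilde g|\rangle_{b,4s}.$$
Lemma 2.4 gives $\langle|g|\rangle_{b,4s}\le C(s/\rho)^{11/20}$. By (P3), $|\tilde g|\le Ce_{\gamma_b[\rho]}$ on $B(b,4s)$. Also $m_1\le1$, and $m_2\le C\langle h_2\rangle_{b,4\rho}$ by (P2). Therefore
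$$|D|\le C(s/\rho)^{11/20}\ e_{\gamma_b[s]}(a)\,\langle e_{\gamma_b[\rho]}\rangle_{b,4s}\ \langle h_2\rangle_{b,4\rho}.$$
By (6) and Lemma 2.3,
$$\mathbb E[|D|;H_\rho]\le C\Big(\frac s\rho\Big)^{11/20}\rho^{-1/2}\,\frac\rho\Delta\,\lambda(\rho)^2=C\Big(\frac s\rho\Big)^{1/20}\frac\rho\Delta\,\lambda(1)\lambda(s). \tag{8}$$

Summing (7) and (8) over the powers of two $\rho\le\Delta$ finishes the proof. ∎

The quantity $q([a,b],[x,y])$ is the probability that $a,b$ have different colours and exactly one of $x,y$ has the third colour. Since $\mathbb P(a|b|x)=T_a+T_b+T_x$, we obtain
$$\begin{aligned}q([a,b],[x,y])&=\mathbb P(a|b|y)+\mathbb P(a|b|x)-2T_x\\&=\mathbb P(a|b|y)+\tfrac13\mathbb P(a|b|x)+\tfrac23(T_a-T_x)+\tfrac23(T_b-T_x).\end{aligned} \tag{9}$$
Proposition 4.1 controls both error terms, by exchanging the roles of $a$ and $b$.

## 5. Proof of Theorem 1 and Corollary 2

For $v\in Q_0$ and $x\in\Lambda$, define
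$$\omega_v=\frac1{\lambda(1)}\sum_{a}[v,a],\qquad\Psi_v(x)=q(\omega_v,[v,x])=\frac1{\lambda(1)}\sum_a\mathbb P(a|v|x),$$
where $a$ ranges over the neighbours of $v$. By Lemma 3.2 and (3),
$$\|\omega_v\|\le C,\qquad0\le\Psi_v(x)\le C\lambda(|v-x|). \tag{10}$$

### Good points

By (2), the average of $q(\omega_v,\omega_v)$ over $Q_0$ is at least a constant $c_0>0$. Call $v$ *good* if $q(\omega_v,\omega_v)\ge c_0/2$. These numbers are bounded above, so the proportion of good vertices is at least $2c_1$ for some constant $c_1>0$.

**Lemma 5.1.** Let $v$ be good.

(a) $\Psi_v(x)\ge c\,\ell(v,x)$ for all $x\in\Lambda$.

(b) If $8\le r\le N$, some $x\in B(v,4r)$ satisfies $\ell(v,x)\ge c\lambda(r)$.

*Proof.* (a) The combination $Y=\ell(v,x)\,\omega_v-\ell(\omega_v)\,[v,x]$ has $\ell(Y)=0$. By Lemma 3.3, $q(Y,Y)\le0$, which reads
$$\ell(v,x)^2\,q(\omega_v,\omega_v)\le2\,\ell(v,x)\,\ell(\omega_v)\,\Psi_v(x).$$
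Since $\ell(\omega_v)\le C$, this proves (a).

(b) Lemma 3.3 gives $\ell(\omega_v)\ge c$, so $\ell(v,a)\ge c\lambda(1)$ for some neighbour $a$. Let $h(w)$ be the conditional probability, given $\gamma_v$, that $w$ and $v$ have different colours. By (P2) and (P3),
$$h(a)\le Ce_{\gamma_v[r]}(a)\langle h\rangle_{v,4r}.$$
To bound $\mathbb E[e_{\gamma_v[r]}(a)h(w)]$, sample $\gamma_w$ first and apply Lemma 2.2, with $A$ the two other roots. With Lemma 2.1, this gives
$$c\lambda(1)\le\mathbb Eh(a)\le Cr^{-1/2}\max_{z,w\in B(v,4r)}\ell(z,w).$$
The triangle inequality for $\ell$ now gives (b). ∎

### The martingale moves at every scale

For a dyadic cube $Q\subset Q_0$, let $\omega_Q$ be the average of $\omega_v$ over $Q$. These averages form a bounded martingale as the cubes are refined. Let $\mathcal E(\sigma)$ be the average of $\|\omega_Q\|^2$ over the cubes of side $\sigma$. By (10), $0\le\mathcal E(\sigma)\le C$.

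Let $M$ and $L$ be large powers of two, to be fixed shortly; the constants $c,C$ will not depend on them. Let $s$ be a power of two with $32M\le s\le N/(4L)$. Call cubes of side $s/M$ *small* and cubes of side $Ls$ *large*.

Call a small cube *useful* if a proportion at least $c_1$ of its vertices are good, and it lies at distance more than $s$ from the complement of its large cube. The first condition holds for a proportion at least $c_1$ of the small cubes. The second fails for a proportion at most $C/L$. So for large $L$, a proportion at least $c_1/2$ of the small cubes are useful. At least the same proportion of large cubes contain a useful cube.

Let $Q$ be useful, and choose a good $x\in Q$. By Lemma 5.1(b), there is $x'\in B(x,s)$ with $\ell(x,x')\ge c\lambda(s)$. The small cube $Q'$ containing $x'$ lies in the same large cube as $Q$. Put
$$y=x+(Ls,0,0),\qquad Z=[x',y]-[x,y].$$
By Lemma 3.2 and (3), $\|Z\|\le C\sqrt L\,\lambda(s)$.

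For $v\in Q\cup Q'$, apply (9) and Proposition 4.1, with $3s$ in place of $s$, to both terms of $Z$. The terms $\mathbb P(a|v|y)$ cancel, leaving
$$3q(\omega_v,Z)=\Psi_v(x')-\Psi_v(x)+O\big(L^{-1/20}\lambda(s)\big).$$
We estimate the main terms as follows.

- For $v\in Q$, (10) gives $\Psi_v(x)\le CM^{-1/2}\lambda(s)$.
- For $v\in Q'$, (10) gives $\Psi_v(x')\le CM^{-1/2}\lambda(s)$.
- For good $v\in Q$, Lemma 5.1(a), Lemma 3.2 and the triangle inequality give $\Psi_v(x')\ge(c-CM^{-1/2})\lambda(s)$.

Averaging, and using $\Psi\ge0$ for the remaining terms, we get
$$q(\omega_Q-\omega_{Q'},Z)\ge\big(c-CM^{-1/2}-CL^{-1/20}\big)\lambda(s).$$
Fix $M$ and $L$ so that the bracket is positive. By (3), $\|\omega_Q-\omega_{Q'}\|\ge\delta$ for some $\delta>0$ independent of $s$ and $R$. So one of $\omega_Q,\omega_{Q'}$ is at distance at least $\delta/2$ from the average over their large cube.

By orthogonality of martingale increments,
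$$\mathcal E(s/M)-\mathcal E(Ls)\ge\frac{c_1}2\cdot\frac{\delta^2}{4(LM)^3}.$$
Sum this over the admissible values $s=32M(LM)^j$, $j\ge0$. The left sides telescope to at most $C$, while the number of terms tends to infinity with $R$. This contradiction proves Theorem 1. ∎

### Proof of Corollary 2

Let $D_n=\{z:|z-(n/2,0,0)|_\infty<n/1000\}$. By [ACHS, Proposition 3.16], in the form recorded in [Cai, Section 5.1], distinct $z,w\in D_n$ satisfy
$$\mathbb P(z\in\gamma[n])\ge cn^{\beta-3},\qquad\mathbb P(z,w\in\gamma[n])\le Cn^{\beta-3}|z-w|^{\beta-3}.$$
Let $I$ count the common points in $D_n$ of two independent copies of $\gamma[n]$. Then $\mathbb EI\ge cn^{2\beta-3}$. Theorem 1 gives $2\beta-6>-3$, so
$$\mathbb EI^2\le\mathbb EI+Cn^{2\beta-6}\sum_{z\ne w\in D_n}|z-w|^{2\beta-6}\le C(\mathbb EI)^2.$$
The Paley–Zygmund inequality proves (a). The spectral dimension of the UST of $\mathbb Z^3$ is $6/(3+\beta)$ by [ACHS], which proves (b). ∎

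## 6. Proof of Theorem 3

A *block* is a finite strongly connected directed graph $S$ with positive edge weights $w$, an entry distribution $\alpha$ and an exit distribution $\nu$. The weight of a tree is the product of its edge weights. Let $Z(u)$ be the total weight of the spanning trees directed towards $u$.

The *random path* of the block is sampled as follows. Choose $u\sim\alpha$ and $u'\sim\nu$ independently. Choose a spanning tree directed towards $u'$ with probability proportional to its weight, and follow it from $u$ to $u'$.

Let $r(S)$ be the probability that two independent random paths share a vertex, and let $r_*$ be its infimum over all blocks. We first show that $r_*=0$.

**Substitution.** Given blocks $S_0$ and $S$, replace each vertex of $S_0$ by a copy of $S$. For $i\ne j$, give the edge $(i,u)\to(j,u')$ the weight
$$\varepsilon\,w_0(i,j)\,\frac{\nu(u)}{Z(u)}\,\alpha(u'),$$
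omitting edges of weight zero. Use the entry law $\alpha_0\otimes\alpha$ and the exit law $\nu_0\otimes\nu$.

In a directed spanning tree, at least one edge leaves each copy not containing the root. As $\varepsilon\to0$, only trees with exactly one such edge per copy, and none leaving the root's copy, retain positive probability. Their weights factorize. In the limit:

- the edges between copies form a weighted tree of $S_0$;
- their tails and heads are independent, with laws $\nu$ and $\alpha$;
- each copy contains an independent weighted tree directed towards its exit vertex.

So the limiting random path is a random path of $S_0$ with each vertex replaced by an independent random path of $S$. Let $J$ be the number of common vertices of two independent random paths of $S_0$. The intersection probability of the new block tends to $1-\mathbb E(1-r(S))^J$. Letting $r(S)\to r_*$ gives
$$r_*\le1-\mathbb E(1-r_*)^J. \tag{11}$$

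**A three-vertex block.** Let $S_0=\{x,y,v\}$, with weights
$$w_0(x,v)=k,\qquad w_0(x,y)=w_0(y,v)=w_0(v,x)=1.$$
Enter at $x$ with probability $p\in(0,1)$, and otherwise at $y$. Exit at $v$ with probability $p$, and otherwise at $y$.

The paths from $x$ to $y$ and from $y$ to $v$ are always single edges. The path from $x$ to $v$ is a single edge with probability $k/(k+1)$. As $k\to\infty$, the vertex set of the random path therefore has this law:

| Vertex set | $\{x,v\}$ | $\{x,y\}$ | $\{y,v\}$ | $\{y\}$ |
|---|---|---|---|---|
| Probability | $p^2$ | $p(1-p)$ | $p(1-p)$ | $(1-p)^2$ |

In this limit $J\le2$, with $\mathbb P(J=0)=2p^2(1-p)^2$ and $\mathbb P(J=2)=2p^2(1-p)^2+p^4$. Inequality (11) becomes
$$r_*\le(1+p^4)\,r_*-\big(2p^2(1-p)^2+p^4\big)r_*^2.$$
Thus $r_*\le p^2/(2(1-p)^2+p^2)$. Letting $p\to0$ gives $r_*=0$.

**The infinite chain.** Add to a block a cemetery, with an edge of weight $\varepsilon\nu(u)/Z(u)$ from each $u$. Run the chain with initial law $\alpha$ and transition probabilities proportional to the weights.

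By Wilson's theorem for Markov chains, its loop-erasure has the law of the path in the weighted tree directed towards the cemetery. As $\varepsilon\to0$, this tree has a single cemetery edge, whose tail has law $\nu$. So the loop-erasure converges in law to the block's random path. Meanwhile, the chain visits every state before being killed with probability tending to $1$.

For each $j\ge1$ we can therefore choose a finite killed chain in which two independent trajectories intersect with probability at least $1/2$, while their loop-erasures intersect with probability at most $2^{-j}$. Put these chains in series. From an initial state $o$, enter chain 1. On being killed in chain $j$, enter chain $j+1$ according to its entry law.

The pieces of a trajectory are independent, and its loop-erasure is the concatenation of their loop-erasures. The two Borel–Cantelli lemmas give the required conclusions.

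To make the chain irreducible, let it return to $o$ with probability $2^{-j-1}$ on leaving chain $j$. Almost surely there are finitely many returns. The trajectory after the last return has the previous law, and its loop-erasure is that of the whole trajectory. ∎

## 7. Proof of Theorem 4

Fix $X_0=a$. From each visited state, draw an arrow to the state that follows its last visit. Following the arrows from $X_k$ gives $\mathrm{LE}(X_k,X_{k+1},\dots)$, and two such rays coincide once they meet. For a state $b$ accessible from $a$, let $E_b$ be the event that $b$ is visited and the rays from $a$ and $b$ are disjoint. It suffices to show $\mathbb P(E_b)=0$.

Exhaust the states accessible from $a$ by finite sets $V_n\ni a,b$, such that each state of $V_n$ is accessible from $a$ within $V_n$. Send the chain to a cemetery $\partial$ when it leaves $V_n$. Let $T_n$ be the tree directed towards $\partial$ given by Wilson's algorithm. Let $m_n\in V_n\cup\{\partial\}$ be the vertex where its paths from $a$ and $b$ merge.

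**The merging point is tight.** Generate these two paths, for all $n$ at once, from independent trajectories $X'$ and $Y$ started at $a$ and $b$. If the trajectories have finitely many common states, then $m_n$ is one of these or $\partial$.

On the event that they have infinitely many common states, [LPS, Theorem 1.1] states that $Y$ almost surely meets $\mathrm{LE}(X')$ infinitely often. Choose $\sigma$ with $Y_\sigma\in\mathrm{LE}(X')$. By transience, $m_n\in\{Y_0,\dots,Y_\sigma\}$ for all large $n$.

In either case, $(m_n)$ takes finitely many values. Hence, as finite sets $A$ increase to the state space,
$$\sup_n\mathbb P(m_n\in V_n\setminus A)\longrightarrow0. \tag{12}$$

**The last-exit arrows embed in $T_n$.** Add the transition $\partial\to a$, which makes the killed chain irreducible. By the Markov chain tree theorem [AT], its last-exit tree evolves as a Markov chain with a stationary law proportional to the tree weights. Observed at visits to $\partial$, this chain preserves the law of $T_n$.

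One such step overwrites the arrows at all visited states by the last-exit arrows of an independent killed trajectory from $a$. So we can couple $X$ and $T_n$ in such a way that $T_n$ contains the last-exit arrows of $X$ killed on leaving $V_n$.

**Conclusion.** In this coupling, if the killed trajectory visits $b$, the paths from $a$ and $b$ both pass through its last state before $\partial$. Thus $m_n\in V_n$.

Fix a finite set $A$. On $E_b$, transience implies that for all large $n$ these two paths meet $A$ in the same sets as the two infinite rays. Those rays are disjoint, so $m_n\in V_n\setminus A$ for all large $n$. By Fatou's lemma,
$$\mathbb P(E_b)\le\sup_n\mathbb P(m_n\in V_n\setminus A).$$
Now (12) gives $\mathbb P(E_b)=0$. ∎

## References

- [ACF] H. W. Alt, L. Caffarelli, A. Friedman, Variational problems with two phases and their free boundaries, *Trans. Amer. Math. Soc.* 282 (1984).
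- [ACHS] O. Angel, D. Croydon, S. Hernandez-Torres, D. Shiraishi, Scaling limits of the three-dimensional uniform spanning tree and associated random walk, *Ann. Probab.* 49 (2021).
- [AT] V. Anantharam, P. Tsoucas, A proof of the Markov chain tree theorem, *Statist. Probab. Lett.* 8 (1989).
- [Cai] G. Cai, A quadratic ancestor inequality for spanning trees, arXiv:2610.22180 (2026).
- [Fo] S. Fomin, Loop-erased walks and total positivity, *Trans. Amer. Math. Soc.* 353 (2001).
- [HP] C. Houdré, V. Pérez-Abreu, Covariance identities and inequalities for functionals on Wiener and Poisson spaces, *Ann. Probab.* 23 (1995).
- [La] G. Lawler, Loop-erased random walk, in *Perplexing Problems in Probability*, Birkhäuser, 1999.
- [LiSo] E. Lieb, A. Sokal, A general Lee–Yang theorem for one-component and multicomponent ferromagnets, *Comm. Math. Phys.* 80 (1981).
- [Liu] Liu, An explicit lower bound for the growth exponent of three-dimensional loop-erased random walk, arXiv:2609.18643 (2026).
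- [LL] G. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
- [LP] R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.
- [LPS] R. Lyons, Y. Peres, O. Schramm, Markov chain intersections and the loop-erased walk, *Ann. Inst. H. Poincaré Probab. Statist.* 39 (2003).
- [LS] X. Li, D. Shiraishi, One-point function estimates for loop-erased random walk in three dimensions, *Electron. J. Probab.* 24 (2019).
- [Ma] R. Masson, The growth exponent for planar loop-erased random walk, *Electron. J. Probab.* 14 (2009).
- [PSSS] Y. Peres, T. Sauerwald, P. Sousi, A. Stauffer, Intersection and mixing times for reversible chains, arXiv preprint, December 2014.
- [Sh] D. Shiraishi, Growth exponent for loop-erased random walk in three dimensions, *Ann. Probab.* 46 (2018).
- [Wa] D. Wagner, Multivariate stable polynomials: theory and applications, *Bull. Amer. Math. Soc.* 48 (2011).
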